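\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\real}{\mathbb{R}}
\newcommand{\complex}{\mathbb{C}}
\newcommand{\integer}{\mathbb{Z}}
\newcommand{\rational}{\mathbb{Q}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Id}{Id}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Global product structure in codimension two]{There are no new codimension two Anosov diffeomorphisms with global product structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an Anosov diffeomorphism with a two-dimensional stable or unstable bundle is topologically conjugate to an infranilmanifold automorphism as soon as it has global product structure. We assume no pinching, no bound on the holonomies, and nothing on the fundamental group. This answers a question of Hammerlindl in codimension two, and it reduces the classification of Anosov diffeomorphisms in dimension at most five to global product structure. The main tools are a selection lemma along stable leaves and a packing lemma along unstable leaves. We also obtain algebraic models for two-dimensional analogues of the Giulietti--Liverani horocycle flows.
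\end{abstract}

\maketitle

\section{Introduction}

\subsection{The results of Baladi, Franks--Newhouse, and Hammerlindl}

Giulietti and Liverani \cite{GL} studied the horocycle flow along the stable foliation of an Anosov diffeomorphism $F$ of the two-torus. Baladi \cite{Ba} proved that its ergodic averages have no deviations (see also Forni \cite{Fo}). Her argument starts from the equality between the Artin--Mazur zeta function of $F$ and that of its linear model. Such a model exists whenever the stable leaves are curves, by the theorem of Franks \cite{Fr} and Newhouse \cite{New}. When the stable leaves are surfaces, the existence of an algebraic model is already an open problem, and it is this problem that we address.

An Anosov diffeomorphism $F$ of a closed connected manifold $M$ is called {\it algebraic} if it is topologically conjugate to a hyperbolic automorphism\footnote{Automorphisms of infranilmanifolds are always understood to be affine, see \cite{Dek}.} of an infranilmanifold. A conjecture going back to Smale \cite{Sm} says that every Anosov diffeomorphism is algebraic. The {\it codimension} of $F$ is $\min\{\dim E^s,\dim E^u\}$. We say that $F$ has {\it global product structure} if, in the universal cover $\widetilde M$, each stable leaf meets each unstable leaf exactly once. Algebraic maps have this property, so the conjecture splits into two statements:
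\begin{itemize}
\item[(I)] every Anosov diffeomorphism has global product structure;
\item[(II)] every Anosov diffeomorphism with global product structure is algebraic.
\end{itemize}
Both hold in codimension one \cite{Fr,New}. In higher codimension, the known results on (II) require quantitative information. Brin and Manning \cite{BM} assume that the spectrum of $F$ is pinched, and Nekrashevych \cite{Nek} assumes a topological form of pinching. Hammerlindl \cite{Ha} shows that $F$ is algebraic if and only if it has {\it polynomial} global product structure: the leafwise distances from $x$ and $y$ to $W^u(x)\cap W^s(y)$ are bounded by a polynomial in the distance between $x$ and $y$. He raises the question of whether global product structure alone is enough.

\subsection{Classification in codimension two and two consequences}

Our main result, Theorem~\ref{main}, is that {\it statement (II) holds in codimension two}, on manifolds of any dimension. It follows (Corollary~\ref{cor1}) that {\it in dimension at most five, an Anosov diffeomorphism is algebraic if and only if it has global product structure.} The second consequence (Corollary~\ref{cor2}) is a description of the horocycle $\real^2$-action and of the zeta function. Statement (I) in codimension two, and statement (II) in codimension three and higher, are not proved here.

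The difficulty is that global product structure bounds the holonomies only through compactness. Nothing is known on the growth of these bounds, and they are composed with each other along a long path in $\widetilde M$. Moreover, unlike in codimension one, the conclusion cannot be that $M$ is a torus: Der\'e \cite{Der} found codimension two examples on nonabelian nilmanifolds.

We compare the slowest and the fastest exponential rates at which distances grow inside unstable leaves. If they agree, a pinching argument in the manner of \cite{BM,Nek} applies. If they differ, we construct a family of disjoint closed sets, called walls, which separate the unstable plane and are permuted by $\pi_1(M)$. The walls could a priori be arranged like a tree, on which $\pi_1(M)$ could act with contraction. Two new lemmas rule out both the branching and the contraction. Lemma~\ref{stall} produces sets that contain a unit ball in {\it every} unstable leaf, and Lemma~\ref{pack} limits how such sets can be packed. The walls are then ordered like a line, on which $\pi_1(M)$ acts by isometries, and this forces $\pi_1(M)$ to be virtually nilpotent.

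\section{Statement of the main theorem and its two corollaries}\label{setting}

Let $F$ be a $C^1$ Anosov diffeomorphism of a closed connected manifold $M$, with global product structure. We use an adapted Riemannian metric: there are $1<\lambda\le\Lambda$ such that $DF$ on $E^u$, and $DF^{-1}$ on $E^s$, multiply norms by factors in $[\lambda,\Lambda]$.

\subsection{The leaf spaces and the group $G$}

We identify $\widetilde M$ with $U\times S$, where the unstable leaves are the sets $U\times\{s\}$ and the stable leaves are the sets $\{u\}\times S$. Both $U$ and $S$ are homeomorphic to Euclidean spaces. Let $G$ be the group of all lifts of all iterates of $F$, and put $\deg g=n$ if $g$ lifts $F^n$. The kernel of $\deg$ is $\Gamma=\pi_1(M)$. We fix a lift $\tilde F$ of $F$. The group $G$ acts on $U$ and on $S$, and its action on $\widetilde M$ is diagonal. A {\it translate} of a subset of $U$ is its image under an element of $G$.

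\subsection{The metrics $d_{s,n}$}

For $n\in\integer$, let $d_{s,n}(u,v)$ be the distance between $\tilde F^n(u,s)$ and $\tilde F^n(v,s)$ inside their unstable leaf. Let $e_{u,n}(s,t)$ be the distance between $\tilde F^n(u,s)$ and $\tilde F^n(u,t)$ inside their stable leaf. These are proper geodesic metrics on $U$ and $S$, and
\begin{equation}\label{scal}
\lambda\, d_{s,n}\le d_{s,n+1}\le\Lambda\, d_{s,n}\, ,\qquad
\lambda\, e_{u,n+1}\le e_{u,n}\le\Lambda\, e_{u,n+1}\, .
\end{equation}
Let $G$ act on $X=U\times S\times\integer$ by $g(u,s,n)=(gu,gs,n-\deg g)$. This action is proper, and we fix a compact set $X_0\subset U\times S\times\{0\}$ with $GX_0=X$. For $x=(u,s,n)$, let $B(x,r)\subset U$ be the open $d_{s,n}$-ball of centre $u$ and radius $r$. Since $\Gamma$ acts on $\widetilde M$ by isometries,
$$
d_{gs,\,n-\deg g}(gu,gv)=d_{s,n}(u,v)\, ,\qquad gB(x,r)=B(gx,r)\, ,
$$
and similarly for $e_{u,n}$. The metrics depend continuously on $s$, respectively $u$, and balls $B(x,r)$ with $x$ in a compact set and $r$ bounded lie in a compact subset of $U$. When we say that a $G$-invariant statement holds for all $x\in X$ {\it by compactness}, we mean that it holds near each point of $X_0$, hence with uniform constants.

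We shall use the following four facts, which are checked in Appendix~\ref{appA}.
\begin{itemize}
\item[(G1)] The action of $\Gamma$ on $U$ is free and minimal.
\item[(G2)] There is $\delta\in(0,1)$ such that $e_{u,n}(s,t)\le\delta$ and $d_{s,n}(u,v)\le1$ imply $d_{t,n}(u,v)\le2$. The same holds with the roles of $U$ and $S$ exchanged.
\item[(G3)] For every $T$ there is $R$ such that $e_{u,n}(s,t)\le T$ implies $B((u,t,n),1)\subset B((u,s,n),R)$.
\item[(G4)] Every compact subset of $U$ has a translate inside any given nonempty open set.
\end{itemize}
We have no information on the dependence of $R$ on $T$ in (G3).

\subsection{The two exponents}

For $n\ge0$, set
$$
L_n=\sup\{d_{s,n}(u,v)\mid d_{s,0}(u,v)\le1\}\, ,\qquad
\ell_n=\inf\{d_{s,n}(u,v)\mid d_{s,0}(u,v)\ge1\}\, ,
$$
where $s$, $u$, and $v$ all vary. By equivariance, for all $j\in\integer$,
\begin{equation}\label{Ll}
\begin{split}
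d_{s,j}(u,v)\le1&\ \Longrightarrow\ d_{s,j+n}(u,v)\le L_n\, ,\\
d_{s,j}(u,v)\ge1&\ \Longrightarrow\ d_{s,j+n}(u,v)\ge \ell_n\, .
\end{split}
\end{equation}
The sequence $\lceil L_n\rceil$ is submultiplicative because the metrics are geodesic. We put\footnote{These are versions of the upper and lower critical exponents of \cite{Nek}.}
$$
\beta_+=\lim_{n\to\infty}\frac{\log L_n}{n}\, ,\qquad
\beta_-=\liminf_{n\to\infty}\frac{\log \ell_n}{n}\, ,
$$
so that $\log\lambda\le\beta_-\le\beta_+\le\log\Lambda$.

\subsection{Statement of results}

\begin{theorem}[Classification in codimension two]\label{main}
Let $F$ be a $C^1$ Anosov diffeomorphism of a closed connected manifold $M$, with $\dim E^u=2$ or $\dim E^s=2$. If $F$ has global product structure, then $\pi_1(M)$ is virtually nilpotent, and $F$ is topologically conjugate to a hyperbolic automorphism of an infranilmanifold.
\end{theorem}

The second assertion follows from the first. Indeed, an Anosov diffeomorphism with global product structure on a manifold with virtually nilpotent fundamental group is algebraic. This is contained in \cite[Theorem 6.1]{Nek}, and the argument goes back to \cite{Fr,BM}.

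\begin{corollary}[Dimension at most five]\label{cor1}
For an Anosov diffeomorphism of codimension at most two, and in particular for any Anosov diffeomorphism of a closed connected manifold of dimension at most five, the following are equivalent: being algebraic, having global product structure, and having polynomial global product structure.
\end{corollary}

\begin{proof}
The first and third properties are equivalent by \cite[Theorem 1.1]{Ha}, and the third implies the second. The second implies the first, by \cite{Fr,New} in codimension one and by Theorem~\ref{main} in codimension two.
\end{proof}

\begin{corollary}[Two-dimensional horocycle actions]\label{cor2}
Assume that $F$ has global product structure and that $\dim E^s=2$. Then some iterate of $F$ has a lift $F'$ to a finite cover of $M$ with the following properties. The stable leaves of $F'$ are the orbits of a free, continuous, uniquely ergodic action $(h^t)_{t\in\real^2}$, and $F'\circ h^t=h^{At}\circ F'$ for a contracting matrix $A$. In addition, $\#\Fix (F')^n=|\det(\Id-D^n)|$ for all $n\ge1$, where $D$ is a hyperbolic matrix with stable part $A$.
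\end{corollary}

\begin{proof}
By Theorem~\ref{main}, we can choose $F'$ topologically conjugate to the map induced on a nilmanifold $N/\Gamma'$ by a group automorphism of $N$, with hyperbolic derivative $D$. The formula for the periodic points is then the Lefschetz formula. The stable subgroup of $N$ is simply connected, nilpotent, and two-dimensional, so it is isomorphic to $\real^2$. We let $h^t$ be its action by left translations. Unique ergodicity follows from \cite{BoMa}.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Replacing $F$ by $F^{-1}$ if needed, we assume that $U$ is a plane. We must show that $\Gamma$ is virtually nilpotent. The classical facts (T1)--(T4) quoted below are stated in Appendix~\ref{appA}.

\subsection{The case of equal exponents}

We begin with the easier case $\beta_-=\beta_+=\beta$, which is a pinching condition; compare \cite[Theorem 7.3]{Nek}. Fix a small $\epsilon>0$. The constants $C$ below may depend on $\epsilon$.

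If $d_{s,0}(u,v)\le1$, there is a path from $u$ to $v$ which, for every $j\ge0$, can be cut into at most $Ce^{(\beta+\epsilon)j}$ subpaths of $d_{s,j}$-diameter at most $1$. To construct it, choose $m$ with $\lceil L_m\rceil\le e^{(\beta+\epsilon)m}$. Divide a $d_{s,m}$-geodesic from $u$ to $v$ into $\lceil L_m\rceil$ equal parts. Do the same with $d_{s,2m}$ between consecutive division points, and so on. The points which are inserted later between two consecutive points of stage $i$ stay within bounded $d_{s,im}$-distance of them, by \eqref{scal}. So the construction converges to a path with the required property.

Fix $(u_0,s_0,0)\in X_0$, and let $\gamma\in\Gamma$ have word length at most $k$, where $k\ge 2$. There are points $(u_i,s_i)$, $0\le i\le N$, with $N\le Ck$, such that $(u_N,s_N)=\gamma(u_0,s_0)$ and
$$
d_{s_i,0}(u_i,u_{i+1})\le1\, ,\qquad e_{u_{i+1},0}(s_i,s_{i+1})\le1\, .
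$$
Let $\alpha\subset U$ be the concatenation of the paths from $u_i$ to $u_{i+1}$ constructed above for $s=s_i$. Let $\sigma\subset S$ be the concatenation of $e_{u_{i+1},0}$-geodesics from $s_i$ to $s_{i+1}$. Let $a,b\ge0$ be the least integers such that $\alpha$ has $d_{s,-a}$-diameter at most $\delta$ for all $s\in\sigma$, and $\sigma$ has $e_{u,b}$-diameter at most $\delta$ for all $u\in\alpha$.

By (G2), the $d_{s,b}$-diameter of $\alpha$ is at most $Cke^{(\beta+\epsilon)b}$ for every $s\in\sigma$. If $a>0$, then by minimality of $a$, \eqref{scal}, and \eqref{Ll}, this diameter is at least $C^{-1}\ell_{a+b}$ for some $s\in\sigma$. Similarly, the $e_{u,-a}$-diameter of $\sigma$ is at most $Ck\Lambda^a$ for every $u\in\alpha$, and if $b>0$ it is at least $\delta\lambda^{b-1}$ for some $u\in\alpha$. Since $\ell_n\ge C^{-1}e^{(\beta-\epsilon)n}$, we get in all cases
$$
(\beta-\epsilon)a\le2\epsilon b+\log k+C\, ,\qquad
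b\log\lambda\le a\log\Lambda+\log k+C\, .
$$
For small $\epsilon$, this gives $a+b\le C\log k$.

Now consider the following route in $X$:
\begin{align*}
(u_0,s_0,0)&\to(u_0,s_0,-a)\to(u_N,s_0,-a)\\
&\to(u_N,s_0,b)\to(u_N,s_N,b)\to(u_N,s_N,0)\, .
\end{align*}
It consists of $2(a+b+1)$ steps. Each step either changes $n$ by one, or moves $u$ or $s$ by at most $1$ in the metric of the current level. As the action of $G$ on $X$ is proper and cocompact, $\gamma$ is a product of $2(a+b+1)$ elements of a fixed finite subset of $G$. There are at most $k^{C}$ such products. So $\Gamma$ has polynomial growth, and it is virtually nilpotent by Gromov's theorem \cite{Gr}.

\subsection{The selection and packing lemmas}

The two lemmas of this subsection hold in any codimension. Given $r>0$, we say that $x=(u,s,n)$ {\it sees} a set $E\subset U$ if $B(x,1)\cap E$ contains a $d_{s,n}$-ball of radius $r$. We write $E^c=U\setminus E$. The proof of the first lemma is an iteration of the kind used for Ekeland's variational principle.

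\begin{lemma}[Selection]\label{stall}
Let $0<r\le1/(4\Lambda)$, and let $H\subset U$ be open, nonempty, and not dense. There are translates $H_k$ of $H$, and points $x_k=(u_k,s_k,0)\in X_0$, such that:
\begin{itemize}
\item[(a)] $u_k\in H_k$, and $x_k$ sees $H_k^c$;
\item[(b)] for each $s\in S$, the point $(u_k,s,1)$ does not see $H_k^c$ if $k$ is large enough.
\end{itemize}
\end{lemma}

\begin{proof}
Call $(u,s,n)$ {\it exposed} if $u\in H$ and $(u,s,n)$ sees $H^c$. Exposed points exist. Indeed, take any $s$ and an interior point $v$ of $H^c$. By \eqref{scal}, there is $n$ with $1/(4\Lambda)\le d_{s,n}(v,H)<1/4$, and it suffices to choose $u\in H$ with $d_{s,n}(u,v)<1/4$.

Fix $k\ge1$. We claim that there is an exposed point $(u,s,n)$ such that no point $(u,t,n+1)$ with $e_{u,n}(s,t)\le k$ is exposed. Otherwise there is an infinite sequence of exposed points $(u,t_i,n+i)$, $i\ge0$, with $e_{u,n+i}(t_i,t_{i+1})\le k$. All these distances are measured at the same point $u$, so \eqref{scal} gives
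$$
e_{u,n+i}(t_0,t_i)\le k(\lambda^{-1}+\cdots+\lambda^{-i})\le \frac{k}{\lambda-1}\, .
$$
By (G3), $B((u,t_i,n+i),1)\subset B((u,t_0,n+i),R)$, with $R$ independent of $i$. The latter balls shrink to $u$, so they are contained in $H$ for large $i$. This contradicts the fact that $(u,t_i,n+i)$ is exposed, and proves the claim.

Choose $g_k\in G$ sending the point given by the claim to some $x_k\in X_0$, and put $H_k=g_kH$. Then (a) holds. For fixed $s$, the numbers $e_{u_k,0}(s_k,s)$ are bounded, hence eventually at most $k$. This gives (b).
\end{proof}

A set $A\subset U$ is called {\it $n$-thick} if, for {\it every} $s\in S$, it contains a $d_{s,n}$-ball of radius $1$. It is {\it thick} if it is $n$-thick for some $n$. If $A$ is $n$-thick, then it is $(n+1)$-thick, and $gA$ is $(n-\deg g)$-thick. In particular, $\Gamma$ preserves the class of $0$-thick sets. By \eqref{scal}, if $r>0$ and $A$ contains a $d_{s,1}$-ball of radius $r$ for every $s$, then $A$ is thick.

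The proof of the second lemma is a dimension count, as for self-similar sets.

\begin{lemma}[Packing]\label{pack}
No nonempty $G$-invariant family $\AAA$ of nonempty open subsets of $U$ has the following property:
\begin{itemize}
\item[(P)] For every $J\ge1$ and every nonempty open $O\subset U$, there is a finite family $\FF\subset\AAA$ of $0$-thick sets such that each $A\in\AAA$ containing $O$ contains $J$ pairwise disjoint members of $\FF$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume (P), and fix $J>\Lambda^{\dim U}$. We claim that there is $R$ such that, for every $x=(u,s,n)\in X$, each $A\in\AAA$ containing $B(x,1)$ contains pairwise disjoint sets $A_1,\dots,A_J\in\AAA$ with
\begin{equation}\label{child}
A_i\supset B((v_i,s,n+1),1)\, ,\qquad d_{s,n}(u,v_i)\le R\, .
\end{equation}
Indeed, let $x=(u,s,0)\in X_0$ and apply (P) to $O=B(x,1/2)$. Each member of $\FF$ contains a ball $B((v,s,0),1)$. If $x'=(u',s',0)$ is close enough to $x$, then $O\subset B(x',1)$, and for each of these finitely many centres $v$,
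$$
B((v,s',1),1)\subset B((v,s',0),1/\lambda)\subset B((v,s,0),1)\, .
$$
So the claim holds near $x$, and it holds everywhere by compactness.

By invariance, some $A\in\AAA$ contains a ball $B(x,1)$ with $x=(u,s,0)$. Apply \eqref{child} $m$ times, always with the same $s$. We obtain $J^m$ pairwise disjoint $d_{s,m}$-balls of radius $1$. By \eqref{scal}, they all lie in $B(x,1+R\lambda/(\lambda-1))$. Each of them has Riemannian volume at least $c\Lambda^{-m\dim U}$ in the leaf $U\times\{s\}$, where $c>0$ is a lower bound for the volumes of unit balls in unstable leaves. This is impossible for large $m$.
\end{proof}

\subsection{Construction of the walls}

From now on $\beta_-<\beta_+$. A {\it continuum} is a compact connected set.

\begin{lemma}\label{holder}
There are a nonconstant continuous function $\varphi:U\to\real$ and a continuum $C\subset U$, not reduced to a point, such that $\varphi$ is constant on every translate of $C$.
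\end{lemma}

\begin{proof}
Fix $\beta_-<\theta<\theta'<\beta_+$. The sequence $L_ne^{-\theta'n}$ is unbounded. Taking its record values, we find infinitely many $n$ such that $L_{n-j}\le e^{-\theta'j}L_n$ for $0\le j\le n$. For these $n$, choose $(u_n,s_n,0)\in X_0$ and $v_n$ with $d_{s_n,0}(u_n,v_n)\le1$ and $d_{s_n,n}(u_n,v_n)\ge L_n/2$. Put $\varphi_n=d_{s_n,n}(u_n,\cdot)/L_n$. By \eqref{Ll}, $d_{s_n,j}(u,v)\le1$ implies $|\varphi_n(u)-\varphi_n(v)|\le e^{-\theta'j}$ for $0\le j\le n$. Along a subsequence, $s_n\to s_+$, and $\varphi_n$ converges locally uniformly to a function $\varphi$, by Arzel\`a--Ascoli. This function is nonconstant, since $\varphi_n(v_n)-\varphi_n(u_n)\ge1/2$, and for all $j\ge0$,
\begin{equation}\label{hol}
d_{s_+,j}(u,v)<1\ \Longrightarrow\ |\varphi(u)-\varphi(v)|\le e^{-\theta'j}\, .
\end{equation}

In the same way, $\liminf\ell_ne^{-\theta n}=0$ gives infinitely many $n$ such that $\ell_ne^{-\theta j}\le\ell_{n-j}$ for $0\le j\le n$. For these $n$, choose $(w_n,t_n,0)\in X_0$ and a $d_{t_n,n}$-geodesic $C_n$ starting at $w_n$, of length at most $2\ell_n$, whose endpoints are at $d_{t_n,0}$-distance at least $1$. We can cut $C_n$ into at most $3e^{\theta j}$ arcs of length less than $\ell_{n-j}$. By \eqref{Ll}, each of them has $d_{t_n,j}$-diameter at most $1$. Along a subsequence, $t_n\to s_-$, and $C_n$ converges in the Hausdorff topology to a continuum $C$, which is not a point. For every $j\ge0$, it is the union of at most $3e^{\theta j}$ sets of $d_{s_-,j}$-diameter at most $1$.

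Let $g\in G$ and $j'=j-\deg g$. For large $j$, we have $e_{u,j'}(gs_-,s_+)\le\delta$ for all $u\in gC$. By (G2), $gC$ is then the union of at most $3e^{\theta j}$ sets of $d_{s_+,j'}$-diameter at most $2$. By \eqref{hol}, the interval $\varphi(gC)$ has length at most $9e^{\theta j-\theta'j'}$, which tends to zero as $j\to\infty$.
\end{proof}

Define $\Phi:U\to\real^G$ by $\Phi(u)=(\varphi(gu))_{g\in G}$. This map is continuous, $G$ permutes its fibres, and each translate of $C$ lies in a fibre. By (G1), $\Phi$ is not constant on any nonempty open set. A {\it wall} is a connected component of a fibre of $\Phi$ whose complement in $U$ is disconnected. Distinct walls are disjoint.

\begin{lemma}\label{sep}
If $\Phi(u)\ne\Phi(v)$, then some wall separates $u$ from $v$.
\end{lemma}

\begin{proof}
Let $\Delta\subset U$ be a closed disc. We call {\it pieces} the connected components of the fibres of $\Phi|_\Delta$. We first show that every piece meets $\partial\Delta$.

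Take distinct points $c,c'\in C$, any $s\in S$, and $g_n\in G$ with $g_n(c,s,n)\in X_0$. As $n\to+\infty$ along a subsequence, $g_nc$ converges, while $g_nc'$ leaves every compact set. Let $w$ be an interior point of $\Delta$. By (G1), there are therefore translates $C_k\not\subset\Delta$ of $C$, containing points $w_k\to w$. The component of $w_k$ in $C_k\cap\Delta$ meets $\partial\Delta$. A Hausdorff limit of these components is a continuum which lies in a fibre of $\Phi$ and joins $w$ to $\partial\Delta$.

Now let $\Delta$ contain $u$ and $v$. Fix a coordinate $\psi$ of $\Phi$ and a number $t$ strictly between $\psi(u)$ and $\psi(v)$. Choose points $y,z\in\partial\Delta$ in the pieces of $u$ and $v$, and let $I_1,I_2$ be the two closed arcs of $\partial\Delta$ between $y$ and $z$. Let $E_i$ be the union of the pieces meeting $I_i$. It is connected. It is also closed, since a Hausdorff limit of pieces lies in a piece. As $E_1\cup E_2=\Delta$, the set $E_1\cap E_2$ is connected, by (T1). It contains $y$ and $z$, so it contains a piece $P_\Delta$ on which $\psi=t$. This piece meets both $I_1$ and $I_2$ away from $y$ and $z$. By (T2), it meets every continuum in $\Delta$ containing $y$ and $z$. Since it misses the pieces of $u$ and $v$, it meets every arc in $\Delta$ from $u$ to $v$.

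Take an increasing sequence of discs $\Delta_k$ whose interiors exhaust $U$. The values $\Phi(P_{\Delta_k})$ lie in the image of a fixed arc from $u$ to $v$, so they have a limit point $\xi$. The fibre $\Phi^{-1}(\xi)$ meets every arc from $u$ to $v$. It contains neither of these two points, because $\psi=t$ on it. By (T1), one of its components separates $u$ from $v$.
\end{proof}

A {\it side} of a wall $K$ is a connected component of $U\setminus K$. A {\it half-space} is a side of some wall. A half-space $H$ is open, connected, and not dense. Its boundary is contained in its wall, and $H^c$ is connected. We shall use the following observation repeatedly:
\begin{itemize}
\item[(N)] If the wall $K'$ of a half-space $H'$ meets a half-space $H$, then $K'\subset H$, and either $H'\subset H$ or $(H')^c\subset H$.
\end{itemize}
Indeed, $K'$ is connected and disjoint from the wall of $H$, so $K'\subset H$. The connected set $H^c$ then misses $K'$, so it is either disjoint from $H'$ or contained in $H'$.

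\subsection{The walls do not branch}

\begin{lemma}\label{thick}
Every half-space is thick.
\end{lemma}

\begin{proof}
Since $\Phi$ is not constant on any open set, there is by compactness some $r\in(0,1/(4\Lambda)]$ such that every $B((u,s,n),1)$ contains two $d_{s,n}$-balls of radius $r$ with disjoint images under $\Phi$. Any given wall misses at least one of these two balls.

Let $H$ be a half-space, and let $H_k$ and $x_k$ be given by Lemma~\ref{stall}. For each $s$, some $d_{s,1}$-ball of radius $r$ in $B((u_k,s,1),1)$ misses the wall of $H_k$. It thus lies in $H_k$ or in $H_k^c$. By (b), it lies in $H_k$ if $k$ is large. So it is enough to find one translate of $H$ which contains $H_k$ for infinitely many $k$.

Assume first that no two translates of $H$ cover $U$. By (G4), some translate $gH$ contains all the balls $B(x_k,1)$. By (a), the wall of $H_k$ meets $B(x_k,1)$. As $H_k\cup gH\ne U$, we get $H_k\subset gH$ from (N).

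Assume now that $H\cup hH=U$ for some $h\in G$. By (a), after passing to a subsequence, all the $H_k$ miss a fixed nonempty open set $O$. Choose $g$ such that the wall of $gH$ meets $O$. This wall is not contained in $H_k$, so it misses $H_k$, by (N). Hence $H_k$ is either contained in $gH$ or disjoint from it, and in the second case $H_k\subset ghH$. One of the two inclusions holds for infinitely many $k$.
\end{proof}

\begin{proposition}\label{nobranch}
There are no three pairwise disjoint half-spaces.
\end{proposition}

\begin{proof}
Suppose that $H_1,H_2,H_3$ are pairwise disjoint, and let $H$ be any half-space. By (G4), there is $g$ such that the walls of all three $gH_i$ meet $H$. The inclusion $gH_i^c\subset H$ holds for at most one $i$, since $H_i^c\cup H_j^c=U$ for $i\ne j$. By (N), $H$ contains two disjoint half-spaces. By induction, it contains $J$ pairwise disjoint half-spaces for every $J$.

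We check that the family of all half-spaces satisfies (P). Let $J$ and $O$ be given. Take two sides $H',H''$ of one wall, and $J$ pairwise disjoint half-spaces inside each of them. By Lemma~\ref{thick}, these $2J$ half-spaces are $n$-thick for a common $n$. Applying $\tilde F^n$ to the whole configuration, we may assume that they are $0$-thick. Applying next an element of $\Gamma$, which preserves $0$-thickness, we may also assume that the wall of $H'$ meets $O$. By (N), every half-space containing $O$ contains $H'$ or $H''$. So (P) holds, in contradiction with Lemma~\ref{pack}.
\end{proof}

\begin{proposition}\label{line}
There are an action of $G$ on $\real$ by homeomorphisms and an equivariant, continuous, open surjection $\pi:U\to\real$, such that $\pi^{-1}(I)$ is connected for every open interval $I$.
\end{proposition}

\begin{proof}
By Proposition~\ref{nobranch}, each wall has exactly two sides. Write $H^*$ for the side opposite to $H$. Let $K\ne K'$ be walls. Let $H$ be the side of $K$ containing $K'$, and let $H'$ be the side of $K'$ not containing $K$. By (N),
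$$
H'\subset H\, ,\qquad H^*\subset (H')^*\, ,\qquad H^*\cap H'=\emptyset\, ,\qquad H\cup (H')^*=U\, .
$$
So two half-spaces are either comparable under inclusion, or disjoint, or cover $U$. Also, $H\mapsto H^*$ reverses inclusions.

Comparability is transitive. Indeed, two incomparable half-spaces contained in $H$ would be disjoint from each other and from $H^*$, contrary to Proposition~\ref{nobranch}. The case of two half-spaces containing $H$ follows by passing to opposite sides. There are thus two classes of mutually comparable half-spaces, and each wall $K$ has one side $K^+$ in the first class and one side $K^-$ in the second. Each element of $G$ preserves or exchanges the two classes. We order the walls totally by setting $K<K'$ if $K'\subset K^+$.

By Lemma~\ref{sep}, every nonempty open set meets a wall, so there is a countable family of walls meeting every such set. If $K<K'$, the open set $K^+\cap(K')^-$ is nonempty, because $U$ is connected. The countable family therefore has a member between any two walls, and a member on each side of any wall. We index it increasingly by the rationals, as $(K_q)_{q\in\rational}$, and we set
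$$
\pi(u)=\sup\{q\in\rational\mid u\in K_q^+\}\, .
$$
This is a real number, since by (G1) every point lies between two walls. The sets
$$
\{\pi>a\}=\bigcup_{q>a}K_q^+\, ,\qquad \{\pi<b\}=\bigcup_{q<b}K_q^-
$$
are open and connected. So $\pi$ is continuous, and $\pi^{-1}((a,b))$ is connected by (T1). As $\pi=q$ on $K_q$, the map $\pi$ is onto. We have $\pi(u)<\pi(v)$ if and only if $u\in K^-$ and $v\in(K')^+$ for some walls $K<K'$. Hence every $g\in G$ induces a monotone bijection of $\real$ with $g\circ\pi=\pi\circ g$.

By compactness, there is $R$ such that $\pi$ takes values on both sides of $\pi(u)$ on every ball $B((u,s,n),R)$. Letting $n\to+\infty$ shows that $\pi$ is open.
\end{proof}

\subsection{The action on the line is isometric}

Let $\Gamma^+\subset\Gamma$ be the subgroup, of index at most two, which preserves the orientation of $\real$. Let $\Gamma_1\subset\Gamma^+$ be the kernel of its action on $\real$. Both subgroups are normal in $G$.

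\begin{proposition}\label{iso}
After a change of coordinate on $\real$, the group $\Gamma^+$ acts by translations, and there is $\kappa>1$ such that every $g\in G$ acts by an affine map of slope $\pm\kappa^{\deg g}$.
\end{proposition}

\begin{proof}
We first find a bounded open interval $I$ such that $\pi^{-1}(I)$ is $0$-thick. Since $\pi$ is open, there is by compactness some $r\in(0,1/(4\Lambda)]$ with the following property: for each of the two components of $\real\setminus\{\pi(u)\}$, the ball $B((u,s,n),1)$ contains two $d_{s,n}$-balls of radius $r$ whose images under $\pi$ are disjoint and lie in that component.

Apply Lemma~\ref{stall} to $H=\{\pi<0\}$. Each $H_k$ is the preimage of an open half-line, with endpoint $q_k$. By (a), the numbers $q_k$ and $\pi(u_k)$ are distinct and belong to $\pi(B(x_k,1))$, hence to a fixed bounded open interval $I$. Fix $s$, and let $k$ be large. In $B((u_k,s,1),1)$, take the two balls of radius $r$ whose images lie on the same side of $\pi(u_k)$ as $q_k$. One of the two images misses $q_k$. By (b), the corresponding ball lies in $H_k$, so its image lies between $\pi(u_k)$ and $q_k$. This shows that $\pi^{-1}(I)$ is thick. Replacing $I$ by some $\tilde F^nI$ makes it $0$-thick.

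Next we show that $\Gamma^+/\Gamma_1$ acts freely on $\real$. Suppose that $\gamma\in\Gamma^+\setminus\Gamma_1$ has a fixed point. After inverting $\gamma$ if needed, there is an open interval $I'$ whose images $\gamma^jI'$, $j\ge0$, are pairwise disjoint and converge to a point. By (G4), there is $g\in G$ with $gI\subset I'$. The intervals $I_j=g^{-1}\gamma^jgI$ are pairwise disjoint and converge to a point $q$. The sets $\pi^{-1}(I_j)$ are $0$-thick, because $g^{-1}\gamma^jg\in\Gamma$. Given a nonempty open set $O\subset U$, choose $\gamma'\in\Gamma$ with $\gamma'q\in\pi(O)$. Then $\gamma'I_j\subset\pi(O)$ for all large $j$. So the family of preimages of open intervals satisfies (P), in contradiction with Lemma~\ref{pack}.

The action of $\Gamma$ on $\real$ is minimal by (G1), so $\Gamma^+/\Gamma_1$ is not cyclic. By (T4), $\Gamma^+$ has a unique minimal set. This set is $\Gamma$-invariant, hence equal to $\real$. By (T4) again, $\Gamma^+$ acts in a suitable coordinate by a dense group of translations. A homeomorphism which normalises such a group is affine, so $G$ acts by affine maps. The square of an element of $\Gamma$ is a translation, so the slopes are $\pm\kappa^{\deg g}$ for some $\kappa>0$. By compactness, the length of $\pi(B((u,s,n),1))$ is at least a constant times $\kappa^{-n}$. This length tends to zero as $n\to+\infty$, so $\kappa>1$.
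\end{proof}

\subsection{End of the proof}

\begin{lemma}\label{abel}
The group $\Gamma_1$ is abelian.
\end{lemma}

\begin{proof}
We first show that every level set $\pi^{-1}(t)$ is path connected. By compactness, there is $R_0$ such that, for all $(u,s,n)$,
\begin{equation}\label{onto}
\pi\bigl(B((u,s,n),R_0)\bigr)\supset[\pi(u)-\kappa^{-n},\pi(u)+\kappa^{-n}]\, .
\end{equation}
Preimages of open intervals are open and connected. So, again by compactness, there is $R_1$ with the following property: if $\pi(u)=\pi(v)=t$ and $d_{s,n}(u,v)\le2R_0+1$, then $u$ and $v$ are joined by a path in
$$
B((u,s,n),R_1)\cap\{|\pi-t|<\kappa^{-n-1}\}\, .
$$
Mark points along this path at successive $d_{s,n+1}$-distances at most $1$. By \eqref{onto}, we can move each intermediate point to $\pi^{-1}(t)$ by a $d_{s,n+1}$-distance at most $R_0$. We obtain a chain from $u$ to $v$ in $\pi^{-1}(t)\cap B((u,s,n),R_0+R_1)$, whose consecutive points are at $d_{s,n+1}$-distance at most $2R_0+1$. Repeat this between consecutive points, with $n+1$ in place of $n$, and so on. By \eqref{scal}, the chains converge to a path from $u$ to $v$ in $\pi^{-1}(t)$. Any two points satisfy $d_{s,n}(u,v)\le2R_0+1$ for some $n$, so $\pi^{-1}(t)$ is path connected.

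By (T3), some level set $Z$ contains no simple triod. It contains no simple closed curve either, since $\pi$ is open and so has no local extremum. Hence any two points of $Z$ are joined by a unique arc in $Z$, and every finite subset of $Z$ lies on such an arc. The union of the arcs joining the points of one $\Gamma_1$-orbit in $Z$ is thus a countable increasing union of arcs. With its natural order, it is isomorphic to an interval of $\real$. The group $\Gamma_1$ acts on it by monotone bijections, and it acts freely by (G1). If $\Gamma_1$ is nontrivial, the interval must be open and the action must preserve the order. So $\Gamma_1$ is abelian by (T4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
It remains to conclude in the case $\beta_-<\beta_+$. The manifold $M$ is aspherical, so the abelian group $\Gamma_1$ is torsion free, of rank at most $\dim M$. It embeds in the finite-dimensional space $V=\Gamma_1\otimes\complex$, on which $G/\Gamma_1$ acts by conjugation. By Proposition~\ref{iso}, $Q=\Gamma^+/\Gamma_1$ is a finitely generated subgroup of $\real$, and conjugation by $\tilde F$ acts on it as multiplication by $\pm\kappa$.

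The characters of $Q$ which occur in $V$ form a finite set, and $\tilde F$ permutes them. So there is an even $N>0$ such that each of them satisfies $\chi(\kappa^Nq)=\chi(q)$ for all $q\in Q$. The subgroup $Q'=(\kappa^N-1)Q$ then acts on $V$ by commuting unipotent maps, and its preimage in $\Gamma^+$ is nilpotent. Since $\kappa>1$, the subgroup $Q'$ has finite index in $Q$. Hence $\Gamma$ is virtually nilpotent.
\end{proof}

\begin{remark}[Higher codimension]
The hypothesis $\dim U=2$ is used only in Lemmas~\ref{sep} and \ref{abel}. If $\dim U\ge3$, Lemma~\ref{holder} still gives a nontrivial $G$-invariant partition of $U$ when $\beta_-<\beta_+$, but its elements need not separate $U$. We do not know what should replace the alternative (N) in that case.
\end{remark}

\appendix
\section{Basic facts used in the proof}\label{appA}

\subsection*{The metrics, and properties (G1)--(G4)}

The leaves are complete $C^1$ submanifolds which vary continuously in the $C^1$ topology. A leafwise path can be pushed to nearby leaves with almost the same length, and a limit of leafwise paths of length at most $r$ is a leafwise path of length at most $r$. This gives the continuity of the metrics. A ball $B(x,r)$ of level $0$ is the projection to $U$ of a subset of a ball of radius $r$ in $\widetilde M$, which gives the relative compactness stated in \S\ref{setting}. Properties (G2) and (G3) follow by compactness.

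For (G1), an element of $\Gamma$ fixing $u$ preserves the leaf $\{u\}\times S$. It is therefore trivial, because the stable leaves in $M$ are simply connected. Global product structure implies that all periodic points of $F$ are homoclinically related. So there is a single basic set, which is both an attractor and a repellor, and hence is equal to $M$. Every stable leaf is then dense in $M$ \cite[\S5.10]{BS}, which means that $\Gamma$ acts minimally on $U$.

For (G4), let $E\subset U$ be compact, fix $(u,s)$, and choose $g_n\in G$ with $g_n(u,s,-n)\in X_0$. By \eqref{scal}, $E\subset B((u,s,-n),C\lambda^{-n})$ for $n\ge0$. So the sets $g_nE$ converge to a point along a subsequence. By (G1), an element of $\Gamma$ sends this point into the given open set.

\subsection*{Classical results}

For (T1) and (T2), see \cite{Ku}.
\begin{itemize}
\item[(T1)] If the closed disc or the plane is the union of two connected sets, both closed or both open, then their intersection is connected. If a closed subset of the plane separates two points, then so does one of its connected components.
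\item[(T2)] Two continua in a closed disc which join interlaced pairs of boundary points intersect.
\item[(T3)] (Moore \cite{Mo}.) A family of pairwise disjoint simple triods in the plane is countable. A simple triod is a set homeomorphic to the letter Y.
\item[(T4)] (H\"older; see \cite[\S6]{Gh}.) A group acting freely on $\real$ by orientation preserving homeomorphisms is abelian. If it is not cyclic, it has a unique minimal set, and if this set is $\real$, the action is conjugate to that of a dense group of translations.
\end{itemize}

\end{document}
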